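\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\sH{{\mathcal H}}
\newcommand\sI{{\mathcal I}}
\newcommand\sK{{\mathcal K}}
\newcommand\sR{{\mathcal R}}
\newcommand\om{\omega}
\newcommand\g{\gamma}
\newcommand\Ga{\Gamma}
\newcommand\eps{\varepsilon}
\newcommand\oo{\infty}
\newcommand\Aut{\mathrm{Aut}}
\newcommand\Stab{\mathrm{Stab}}
\newcommand\BS{\mathrm{BS}}
\DeclareMathOperator{\diam}{diam}

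\title{Self-avoiding walks and drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Duminil-Copin and Hammond proved that self-avoiding walk on $\ZZ^d$, $d\ge2$,
has zero speed. The corresponding question is studied here for graphs
that need have neither the symmetries nor the polynomial growth of a lattice.

It is proved that self-avoiding walk has zero drift with respect to every
unimodular height function, on every quasi-transitive graph of at least
quintic growth. The height function may take values in a Euclidean space on
which the automorphisms act by arbitrary isometries, and linear drift is
exponentially unlikely. This answers a question of Benjamini about $G\times\ZZ$,
for all unimodular transitive $G$ of at least quartic growth.

It follows that self-avoiding walk is sub-ballistic in the graph metric on
every Cayley graph of a polycyclic group of exponential growth, of a
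Baumslag--Solitar group $\BS(1,m)$ with $m\ge2$, and of a lamplighter group over $\ZZ$.
\end{abstract}

\maketitle
\tableofcontents

\part{Background, and outline of results}

\section{Introduction}\label{sec:intro}

\subsection{Background}

Choose uniformly at random one of the $n$-step paths that start at a given
vertex of an infinite graph and never revisit a vertex. This
\emph{self-avoiding walk} is called \emph{ballistic} if it typically travels
a distance of order $n$, and \emph{sub-ballistic} if it travels a distance $o(n)$.
It is a basic problem to decide which alternative holds on a given transitive graph.

Ballisticity has been established for several classes of non-amenable graphs.
These include hyperbolic lattices \cite{Ben,MW}, graphs with small spectral radius or
large girth \cite{NP}, non-unimodular graphs \cite{Hut}, and graphs with
infinitely many ends \cite{LLP}. In the other direction, Hara and Slade \cite{HS}
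showed that the walk is diffusive on $\ZZ^d$ for $d\ge5$, and Duminil-Copin and
Hammond \cite{DH} proved sub-ballisticity for all $d\ge2$. Quantitative
versions of the last result are known for the hexagonal lattice \cite{KP} and for $\ZZ^d$ \cite{APPP}.

The proof in \cite{DH} unfolds walks by reflection, and then turns
pieces of them through a right angle. Neither operation is available on a general
Cayley graph. The question of speed on other transitive graphs is raised in
\cite{DH}. Benjamini \cite[Sect.\ 3]{Ben} asked specifically whether the walk on
$G\times\ZZ$, with $G$ infinite and transitive, is sub-ballistic in the
$\ZZ$ direction. The amenable groups of exponential growth are natural test cases. Simple
random walk has zero speed on the most familiar of these \cite{Kai,KV},
although there is ample room for a self-avoiding walk to escape.

Our results fall under two headings. The first concerns drift in a prescribed direction,
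and the second concerns speed in the graph metric.

\subsection{Drift}

The $\ZZ$-coordinate of $G\times\ZZ$ is an example of a graph height function in
the sense of Grimmett and Li \cite{GL}. We work with a vector-valued version
of this notion, given at Definition \ref{def:height}.
\begin{enumerate}[\rm(a)]
\item (Theorem \ref{thm:main}) On a quasi-transitive graph of at least quintic
growth, every unimodular height function varies by $o(n)$ along the $n$-step
self-avoiding walk, with an exponential bound for the probability of linear variation.
No symmetry that reverses or rotates the height is assumed.
\item (Corollary \ref{cor:product}) Benjamini's question has an affirmative
answer whenever $G$ is unimodular and has at least quartic growth.
\end{enumerate}
The cases left out by these hypotheses are listed in Remark \ref{rem:limits}.

\subsection{Speed on solvable groups}

On certain groups, a path cannot travel a linear distance unless some height
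function drifts along it. By this route we prove at Theorem \ref{thm:groups} that self-avoiding
walk is sub-ballistic on every locally finite Cayley graph of
\begin{enumerate}[\rm(a)]
\item a virtually polycyclic group of exponential growth, such as a lattice in Sol,
\item a Baumslag--Solitar group $\BS(1,m)$ with $m\ge2$,
\item a lamplighter group $A\wr\ZZ$ with $A$ finite and non-trivial.
\end{enumerate}

The plan for real-valued heights is taken from \cite{DH}: linear drift forces
Kesten's irreducible bridges \cite{Kes} to have finite mean length, and this
is then shown to be impossible. Both steps are carried out differently here. The first
uses rare, bounded modifications of a stationary walk of maximal entropy.
The second folds a long bridge twice, and a heat-kernel estimate keeps the
three strands apart.

Sections \ref{sec:notation} and \ref{sec:height} contain the definitions.
The main theorem is stated in Section \ref{sec:drift} and applied to groups in
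Section \ref{sec:groups}. Its proof occupies Sections \ref{sec:entropy}--\ref{sec:proof}.

\section{Graphs and self-avoiding walks}\label{sec:notation}

\subsection{Graphs}

Throughout, $G=(V,E)$ is an infinite, connected, locally finite, simple graph
with origin $o$. A subgroup $\sH\le\Aut(G)$ is \emph{quasi-transitive} if it has
finitely many orbits in $V$, and we assume that such a subgroup exists.
We say that $G$ has \emph{at least quintic growth} if, for some $c>0$, the ball of
radius $r$ about $o$ contains at least $cr^5$ vertices for all $r$. Quartic growth
is defined likewise. By theorems of Gromov and Trofimov, the only
graphs that fail to have at least quintic growth are those of polynomial growth with
degree $1$, $2$, $3$, or $4$ (see \cite[Sect.\ 5]{Wo}).

Let $\Stab_v$ be the stabilizer of $v$ in $\sH$. The group $\sH$ is
\emph{unimodular} if $|\Stab_u v|=|\Stab_v u|$ whenever $u$ and $v$ lie in the same orbit.
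Groups that act freely are unimodular, and unimodularity passes to subgroups of
finite index. We use it through the mass-transport principle \cite[Sect.\ 8.2]{LP},
in two forms. Let $\sH$ be quasi-transitive and unimodular, let $O$ be an orbit,
and let $w\in O$. For every $\phi:V\times V\to[0,\oo]$ that is invariant under the
diagonal action of $\sH$,
\begin{align}
\sum_{y\in O}\phi(w,y)&=\sum_{y\in O}\phi(y,w),\label{eq:mtp}\\
\sup_{v\in V}\sum_{y\in O}\phi(y,v)&\le C\sum_{v\in V}\phi(w,v),\label{eq:mtp2}
\end{align}
where $C$ depends only on $G$ and $\sH$.

\subsection{Self-avoiding walks}

A walk $\om=(\om_0,\dots,\om_n)$ has length $|\om|=n$, and is a
\emph{self-avoiding walk} (SAW) if its vertices are distinct. Let $\sigma_n(v)$
count the $n$-step SAWs from $v$. By \cite{Ham}, there is a
\emph{connective constant} $\mu\ge1$ with
\begin{equation}\label{eq:mu}
\sigma_n(v)=\mu^n e^{o(n)},\qquad v\in V.
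\end{equation}
The uniform measure on $n$-step SAWs from $o$ is denoted $\PP_n$.
The \emph{loop-erasure} of a finite walk is obtained by deleting its loops in the
order of their creation. It is a SAW with the same endpoints.

\section{Height functions}\label{sec:height}

\begin{definition}\label{def:height}
A \emph{Euclidean height function} is a pair $(F,\sH)$, where $F:V\to\RR^d$ and
$\sH\le\Aut(G)$ is quasi-transitive, for which there is a homomorphism
$\pi$ from $\sH$ to the orthogonal group of $\RR^d$ such that
\begin{equation}\label{eq:equiv}
F(\g u)-F(\g v)=\pi(\g)\bigl(F(u)-F(v)\bigr),\qquad u,v\in V,\ \g\in\sH.
\end{equation}
It is \emph{unimodular} if $\sH$ is unimodular. It is a \emph{real height function}
if $d=1$ and $\pi$ is trivial.
\end{definition}

Such an $F$ is Lipschitz, since $\sH$ has finitely many orbits of edges. Every
graph height function of \cite{GL} is a real height function.

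Suppose that $G$ is a Cayley graph of a group $\Ga$, and that a finite-index subgroup $\sH$ acts
on $\RR^d$ by affine isometries. Choose representatives $t_i$ of the cosets $\sH t_i$, and set
\begin{equation}\label{eq:orbitmap}
F(\g t_i)=\g\cdot 0,\qquad \g\in\sH.
\end{equation}
With $\sH$ acting on $G$ by left multiplication, $(F,\sH)$ is a unimodular
Euclidean height function. The group $\pi(\sH)$ may be infinite, and we need this
generality for polycyclic groups.

\part{Results on drift and speed}

\section{Absence of drift}\label{sec:drift}

For a walk $\om$, write $\diam F(\om)=\max_{i,j}|F(\om_i)-F(\om_j)|$.

\begin{theorem}\label{thm:main}
Let $G$ have at least quintic growth, and let $(F,\sH)$ be a unimodular Euclidean
height function on $G$. For every $a>0$ there exists $c>0$ such that
\begin{equation}\label{eq:main}
\PP_n\bigl(\diam F(\om)\ge an\bigr)\le e^{-cn}\qquad\text{for all large }n.
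\end{equation}
\end{theorem}

The proof is completed in Section \ref{sec:proof}.

\begin{corollary}\label{cor:product}
Let $G$ have at least quartic growth and a unimodular, quasi-transitive
group of automorphisms. Then \eqref{eq:main} holds on $G\times\ZZ$ with $F$ the
$\ZZ$-coordinate.
\end{corollary}

\begin{proof}
The product has at least quintic growth. The product of the given group
with the translations of $\ZZ$ is quasi-transitive and unimodular, and it preserves
differences of $F$.
\end{proof}

\begin{remark}\label{rem:limits}
Unimodularity cannot be dropped from Theorem \ref{thm:main}. On the $3$-regular tree,
the Busemann function of an end is a real height function for the stabilizer
of that end, and it varies by at least $n/2$ along every $n$-step SAW.
Some growth condition is needed also, as is shown by $G=\ZZ$. Our proof does not
treat polynomial growth of degree $2$, $3$, or $4$, although the hypercubic lattices
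are covered by \cite{DH}. Accordingly, we do not answer Benjamini's question when $G$ is
non-unimodular or has growth of degree at most $3$.
\end{remark}

\section{Polycyclic, Baumslag--Solitar, and lamplighter groups}\label{sec:groups}

Let $\diam\om$ denote the diameter of the vertex-set of $\om$ in the metric of $G$.

\begin{theorem}\label{thm:groups}
Let $\Ga$ be one of the following:
\begin{enumerate}[\rm(a)]
\item a virtually polycyclic group of at least quintic growth,
\item $\BS(1,m)=\ZZ[1/m]\rtimes\ZZ$, where $m\ge2$,
\item $A\wr\ZZ$, where $A$ is a non-trivial finite group.
\end{enumerate}
Let $G$ be any locally finite Cayley graph of $\Ga$. For every $a>0$ there
exists $c>0$ such that $\PP_n(\diam\om\ge an)\le e^{-cn}$ for all large $n$.
\end{theorem}

This is deduced from Theorem \ref{thm:main} by a distortion argument of the kind
used for random walks (compare \cite{Kai}).
Let $L$ be a compactly generated, locally compact group with word length $|\cdot|$.
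We call a closed normal subgroup $R$ \emph{compressible} if, for every $\eps>0$,
there exists $k$ with the following property: for all large $D$, any product of $k$ elements
of $R$ with lengths at most $D$ has length at most $\eps kD$.

\begin{lemma}\label{lem:compress}
Let $R$ be compressible in $L$, and let $C\ge1$. Consider a sequence of paths
$(g_0,\dots,g_n)$ in $L$, with $n\to\oo$ and $|g_{i-1}^{-1}g_i|\le C$.
If their images in $L/R$ have diameter $o(n)$, then the paths have diameter $o(n)$.
\end{lemma}

\begin{proof}
We may take $g_0=1$. Given $\eps$, choose $k$ as above. For $m\le n$, take times
$0=t_0\le\dots\le t_k=m$ with gaps at most $1+n/k$. Write $g_{t_i}=r_iy_i$, where
$r_i\in R$, $r_0=1$, and $|y_i|=o(n)$ uniformly in $i$ and $m$. The elements
$$
r_{i-1}^{-1}r_i=y_{i-1}\,(g_{t_{i-1}}^{-1}g_{t_i})\,y_i^{-1}
$$
have lengths at most $D=2Cn/k$ when $n$ is large. Their product is $r_k$, whence
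$|g_m|\le 2C\eps n+o(n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
All these groups have at least quintic growth. We shall find a unimodular Euclidean
height function such that, for any sequence of $n$-step walks with $n\to\oo$,
\begin{equation}\label{eq:control}
\diam F(\om)=o(n)\quad\text{implies}\quad\diam\om=o(n).
\end{equation}
Given $a>0$, there is then $a'>0$ such that $\diam\om\ge an$ implies
$\diam F(\om)\ge a'n$ for large $n$, and Theorem \ref{thm:main} applies.

In cases (b) and (c), let $F$ be the projection onto $\ZZ$. By Lemma
\ref{lem:compress}, it is enough that its kernel $R$ be compressible, and we may
check this with the standard generators. In (b), an element of $R$ of length at most
$D$ equals $j/m^D$ for an integer $j$ with $|j|\le Dm^{2D}$. A sum of $k$ such elements has
length $O(D+\log k)$, by expansion in base $m$. In (c), an element of $R$ of
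length at most $D$ is supported in $[-D,D]$, so that any product of such elements has length $O(D)$.

In case (a), we use three structure theorems.
\begin{enumerate}[\rm(i)]
\item Some finite-index subgroup $\sH$ of $\Ga$ is a cocompact lattice in a
connected, simply connected, solvable Lie group $L$, \cite[Thm 4.28]{Rag}.
\item The group $L$ has a closed, connected, normal subgroup $R$, its exponential radical,
such that $L/R$ has polynomial growth, and such that $|r|$ is comparable with
$\log(1+|r|_R)$ for $r\in R$, up to multiplicative and additive constants.
Here $|\cdot|_R$ is a word length on $R$. See \cite{Osin}, and also \cite[Sect.\ 6]{Cor}.
\item A connected, simply connected, solvable Lie group of polynomial growth embeds
as a closed cocompact subgroup of some $N\rtimes T$, where $N$ (the nilshadow) is a simply connected
nilpotent Lie group and $T$ is a compact group of automorphisms of $N$, \cite{AG,Bre}.
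\end{enumerate}
Apply (iii) to $L/R$, and write $N/[N,N]=\RR^d$. We obtain homomorphisms
\begin{equation}\label{eq:chain}
\sH\to L\to L/R\to N\rtimes T\to\RR^d\rtimes T.
\end{equation}
Give $\RR^d$ a $T$-invariant inner product. The last group then acts on $\RR^d$ properly,
transitively, and isometrically, and we define $F$ by \eqref{eq:orbitmap}.

A walk of $G$ stays within bounded distance of a path in $\sH$ with bounded steps. We
pull back the property of having diameter $o(n)$ along \eqref{eq:chain}.
The first and third maps are quasi-isometries. The kernel of the second is compressible since,
by (ii), a product of $k$ elements of $R$ with lengths at most $D$ has length $O(D+\log k)$.
The fourth map is a composition of quotients by successive terms of the lower central series of $N$.
Suppose that $N$ has class $q\ge2$. An element $z$ of the last non-trivial term of this series has
length comparable with $\|z\|^{1/q}$, up to an additive constant, \cite{Gui}.
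A product of $k$ such elements with lengths at most $D$ therefore has length $O(k^{1/q}D)$,
and this term is compressible in $N\rtimes T$. Repeated use of Lemma
\ref{lem:compress} yields \eqref{eq:control}.
\end{proof}

\part{Remaining proofs}

\section{Stationary walks of maximal entropy}\label{sec:entropy}

Fix a Euclidean height function $(F,\sH)$, and let $\sK$ be the closure of $\pi(\sH)$.
Neither growth nor unimodularity is used before Section \ref{sec:fold}.
The ergodic theory that we need may be found in \cite{Pet,Wal}.

We first encode walks as words (see \cite{AB} for this viewpoint on Cayley graphs).
Let $W\ni o$ be a set of representatives of the orbits of $\sH$. The \emph{type}
$\bar v$ of $v\in V$ is the representative of its orbit. A \emph{letter} is a
directed edge $e=[w,v\rangle$ with $w\in W$. It has \emph{source} $w$ and
\emph{target} $\bar v$, and we fix $\g_e\in\sH$ with $\g_e\bar v=v$. There are
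finitely many letters. A \emph{word} is a sequence $e_1e_2\cdots e_n$ in which the
target of each letter is the source of the next. Its \emph{frames} $g_i$ and its \emph{walk} $(x_i)$ are given by
\begin{equation}\label{eq:frames}
g_0=1,\qquad g_i=g_{i-1}\g_{e_i},\qquad x_i=g_i(\text{target of }e_i),
\end{equation}
with $x_0$ the source of $e_1$. This is a bijection between words and walks that start in $W$.
The walk of a subword is an $\sH$-image of the corresponding subwalk.
A \emph{$w$-word} is a word whose walk starts and ends at vertices of type $w$. It may be
inserted into another word at any time of type $w$.

Let $X$ be the compact space of doubly infinite words $x=(e_i)$ all of whose finite
subwords have self-avoiding walks, and let $\theta$ be the shift. Formula \eqref{eq:frames}
defines $g_i$ and $x_i$ for all $i\in\ZZ$, and $(\theta^tx)_i=g_t^{-1}x_{t+i}$.
By \eqref{eq:mu}, every $\theta$-invariant probability measure on $X$ has entropy at most
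$\log\mu$. We call such a measure \emph{maximal} if it is ergodic and has entropy $\log\mu$.

\begin{lemma}\label{lem:velocity}
Let $\nu$ be an invariant probability measure on $X$. For $\nu$-almost every $x$,
the ratio $(F(x_m)-F(x_0))/m$ has a common limit $U(x)$ as $m\to\oo$ and as $m\to-\oo$.
Furthermore,
\begin{equation}\label{eq:covariant}
U(x)=\pi(g_t)U(\theta^tx),\qquad t\in\ZZ.
\end{equation}
\end{lemma}

\begin{proof}
The map $(x,\kappa)\mapsto(\theta x,\kappa\pi(g_1))$ of $X\times\sK$ is invertible, and preserves
the product of $\nu$ and Haar measure. The ergodic sums of the function
$\kappa(F(x_1)-F(x_0))$ are $\kappa(F(x_m)-F(x_0))$. The first claim holds because forward
and backward ergodic averages have the same limit, and the second holds by \eqref{eq:equiv}.
\end{proof}

\begin{lemma}\label{lem:maximal}
Suppose that, for some $a>0$, there is no $c>0$ satisfying \eqref{eq:main}. Then there is a
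maximal measure under which $|U|$ is almost surely equal to a strictly positive constant.
\end{lemma}

\begin{proof}
We follow the usual proof of the variational principle. Along some sequence of values of $n$,
the set $\Omega_n$ of $n$-step SAWs from $o$ with $\diam F(\om)\ge an$ has size $\mu^ne^{o(n)}$.
Choose $\om$ uniformly from $\Omega_n$. Let $\nu_{n,m}$ be the law of the block
$e_{t+1}\cdots e_{t+m}$ of its word, where $t$ is uniform on $\{0,\dots,n-m\}$.
Along a subsequence, these laws converge for every $m$ to the marginals $\nu_m$ of an
invariant measure $\nu$ on $X$.

Fix $m$, cut the word into consecutive $m$-blocks, and average over the $m$ possible
offsets. By the subadditivity and concavity of the Shannon entropy $H$,
$$
\log|\Omega_n|\le\frac nm H(\nu_{n,m})+O(m).
$$
Thus $H(\nu_m)\ge m\log\mu$, and $\nu$ has entropy $\log\mu$. The same cutting, with the
triangle inequality, gives
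$$
an\le\frac1m\sum_{t=0}^{n-m}|F(\om_{t+m})-F(\om_t)|+O(m).
$$
Therefore $\int|F(x_m)-F(x_0)|\,d\nu\ge am$, and $\int|U|\,d\nu\ge a$ by bounded convergence.

The entropy of $\nu$ is the average of those of its ergodic components, so almost every
component is maximal. The function $|U|$ is $\theta$-invariant by \eqref{eq:covariant}, and
is a strictly positive constant on a non-null set of components.
\end{proof}

\section{Sparse surgery}\label{sec:surgery}

Suppose that a walk of maximal entropy is modified about once in every $N$ steps, at bounded
cost per modification. The choice of each location is worth about $\log N$ in entropy.
It must therefore be impossible to recover the locations from the modified walk.
In this section we make this precise.

Let $\nu$ be maximal, and let $\sR\subseteq X$ satisfy $\nu(\sR)>0$. A time $t$ is
\emph{regular} for $x$ if $\theta^tx\in\sR$. Given positive integers $N$ and $k$, let
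$n=(2k+2)N$, and call the intervals $[2iN,(2i+1)N)$, $1\le i\le k$, the \emph{slots}.
A \emph{selection} for $x$ is a set $J$ of regular times lying in distinct slots.

Suppose that, at each $t\in J$, we insert into $e_1\cdots e_n$ a $w$-word $\xi_t$, where $w$ is
the type of $x_t$. Let $\om'$ be the walk of the resulting word. It consists of the
insertions together with \emph{legs}, numbered $0,1,\dots,|J|$. Each leg is an $\sH$-image of a piece of the
walk of $x$, and so is self-avoiding.

A \emph{surgery rule} is a choice of the words $\xi_t$, for all large $N$, all $k$, all $x\in\sR$,
and all selections $J$. We require that there be constants $\eta,\ell>0$ and a Lipschitz function $\psi:V\to\RR$,
independent of $N$, $k$, $x$, and $J$, such that:
\begin{enumerate}[\rm(S1)]
\item every $\xi_t$ has length at most $\ell$,
\item for every $m$, the function $\psi$ increases by at least $\eta m-\ell$ over the first
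$m$ steps of any leg that follows an insertion, and over the last $m$ steps of any leg that precedes one.
\end{enumerate}
Constants below may depend on the rule, but not on $N$, $k$, $x$, or $J$.

A leg between two insertions has at least $N$ steps. When $N$ is large, half of its guaranteed gain
in $\psi$ outweighs the bounded loss at an adjacent insertion. Hence there is a constant $C_0$ such
that, for any time $\tau$ of $\om'$ belonging to an insertion (endpoints included),
\begin{equation}\label{eq:monotone}
\psi(\om'_j)-\psi(\om'_i)\ge\tfrac12\eta(j-i)-C_0,\qquad i\le\tau\le j.
\end{equation}
If $\om'_i=\om'_j$ with $i<j$, then $[i,j]$ contains such a time $\tau$, and so $j-i\le 2C_0/\eta$.

Fix an integer $M>\ell+2C_0/\eta$. The \emph{window} of $t\in J$ is the $2M$-step subwalk of $\om'$ centred
at the start of $\xi_t$. For large $N$, the windows are disjoint, and any two visits of $\om'$ to the
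same vertex belong to a single window. On replacing every window by its loop-erasure, we obtain a
SAW $\om''$ of length at most $n+\ell k$.

Let $s_t$ be the time at which the erased window of $t$ begins in $\om''$. Let $I_t$ be the slot
containing $t$, translated by $s_t-t$. Then $s_t\in I_t$, and every other $s_{t'}$ is at distance at least $N/2$
from $I_t$. We call the rule \emph{traceable} if there exist a constant $M'$ and a function $\Lambda$
such that, for all large $N$,
\begin{equation}\label{eq:trace}
|\Lambda(\om'',I_t,j)-s_t|\le M'
\end{equation}
whenever $t$ is the $j$th element of $J$ and $1<j<|J|$.

\begin{proposition}\label{prop:surgery}
A maximal measure admits no traceable surgery rule.
\end{proposition}

\begin{proof}
Suppose that there is such a rule, and let $\rho=\nu(\sR)$. Call a slot \emph{good} if it contains at least
$\rho N/2$ regular times. Fix $N$ so large that $\rho N\ge2$ and, by the ergodic theorem,
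each slot is good with probability at least $1-\rho/4$. By Markov's inequality, with probability
at least $\rho/2$ we have that $x\in\sR$ and at least half of the slots are good. By the
Shannon--McMillan--Breiman theorem, such $x$ give rise to at least $\mu^ne^{-o(k)}$ distinct words
$e_1\cdots e_n$ as $k\to\oo$. For each of these words, fix one such $x$. It has at least
$(\rho N/2)^{k/2}$ selections.

We bound the number of pairs $(e_1\cdots e_n,J)$ that produce a given $\om''$. Record which slots meet $J$.
For each $t\in J$, record the word of its window, the length of $\xi_t$, and the length of the erased window.
There are at most $C_1^k$ possible records. The record determines every difference $s_t-t$, and hence every $I_t$.
By \eqref{eq:trace}, there remain at most $N^2(2M'+1)^k$ possibilities for the times $s_t$.
Given these, we recover $\om'$ by restoring the windows in order. We then recover
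$e_1\cdots e_n$ and $J$ by deleting the insertions from the word of $\om'$.

The walks $\om''$ start in $W$ and have length at most $n+\ell k$. By \eqref{eq:mu},
$$
\mu^n(\rho N/2)^{k/2}\le C_1^k(2M'+1)^k\mu^{n+\ell k}e^{o(k)}.
$$
Let $k\to\oo$ to obtain $(\rho N/2)^{1/2}\le C_1(2M'+1)\mu^\ell$. This is false for large $N$.
\end{proof}

\section{From drift to bridges}\label{sec:bridges}

In this section and the next, $(h,\sH)$ is an unbounded real height function. Each letter has
a well-defined increment of $h$. The map $\g\mapsto h(\g o)-h(o)$ is a non-zero homomorphism,
so some $o$-word has strictly positive total increment. Regard this word as a closed walk in the finite
directed graph of types and letters, and split it into simple cycles. One of these cycles, say
$\zeta$, has strictly positive increment. By adding to $h$ a function that is constant on each orbit,
we may make the increments of the letters of $\zeta$ equal. This changes $h$ by a bounded amount,
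and does not affect $U$. We may therefore assume that:
\begin{equation}\label{eq:climb}
\text{$h$ is strictly increasing along some non-empty $w_0$-word $\zeta$, where $w_0\in W$.}
\end{equation}

Let $O=\sH w_0$. Adapting \cite{HW,Kes}, we call a SAW $\beta$ of length $n\ge1$ a
\emph{bridge} if its endpoints lie in $O$, and $\beta_0$ is its unique lowest vertex and $\beta_n$ its
unique highest vertex. A \emph{renewal time} of a finite or infinite walk $\om$ is a time $t$
with $\om_t\in O$ such that all earlier vertices are strictly lower than $\om_t$, and all later
vertices are strictly higher. A bridge is \emph{irreducible} if its only renewal times are $0$ and $n$.
Concatenations of bridges are bridges, and every bridge factorizes uniquely into irreducible ones.

Let $\sI$ be the set of irreducible bridges from $w_0$. For $z<1/\mu$, we have
$\sum_k(\sum_{\beta\in\sI}z^{|\beta|})^k\le\sum_n\sigma_n(w_0)z^n<\oo$. Therefore,
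\begin{equation}\label{eq:kraft}
\sum_{\beta\in\sI}\mu^{-|\beta|}\le1.
\end{equation}

\begin{proposition}\label{prop:renewal}
Assume \eqref{eq:climb}. If there is a maximal measure $\nu$ under which $U>0$ almost surely, then
\begin{equation}\label{eq:finite}
\sum_{\beta\in\sI}\mu^{-|\beta|}=1,\qquad
\lambda:=\sum_{\beta\in\sI}|\beta|\,\mu^{-|\beta|}<\oo.
\end{equation}
\end{proposition}

\begin{proof}
Since $\pi$ is trivial, $U$ is almost surely a constant, which we write as $2\eta$.

We prove first that renewal times exist. Suppose that almost surely there are none.
Let $\sR$ be the set of $x$ that have no renewal time and satisfy
$$
h(x_m)-h(x_0)\ge\eta m-\ell_0,\qquad h(x_0)-h(x_{-m})\ge\eta m-\ell_0,\qquad m\ge0,
$$
where $\ell_0$ is so large that $\nu(\sR)>0$. For each type $w$, fix a word $p_w$ from type $w$
to type $w_0$, and a word $q_w$ from type $w_0$ to type $w$. Let $b$ be the Lipschitz constant of $h$.
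Choose $r$ such that the increment of $\zeta^r$ exceeds $\ell_0+b(|p_w|+|q_w|)$ for every $w$.
At a selected time of type $w$, insert
$$
\xi_t=p_w\zeta^{r}\zeta^{r}q_w.
$$
This is a surgery rule with $\psi=h$, and we claim that it is traceable.

The time between the two copies of $\zeta^r$ is a renewal time of $\om'$. Indeed, the required
inequalities hold within $\xi_t$ and the two adjacent legs by the choice of $r$, and they hold elsewhere by
\eqref{eq:monotone} when $N$ is large. No loop straddles a renewal time. Hence $\om''$ has a
renewal time in $[s_t,s_t+2M]$.

Conversely, let $t<t'$ be consecutive members of $J$, and let $t+M_1<i<t'-M_1$, where $M_1$ is a large constant.
Since $t$ and $t'$ are regular, we have $h(x_m)<h(x_i)$ for $m\le t+M$, and $h(x_m)>h(x_i)$ for
$m\ge t'-M$. The piece of $x$ between times $t+M$ and $t'-M$ appears intact in $\om''$, up to an element of $\sH$.
If the time corresponding to $i$ were a renewal time of $\om''$, then $i$ would be a
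renewal time of $x$, contrary to the definition of $\sR$.

Thus every renewal time of $\om''$ between the first and last windows lies within bounded distance
of some $s_t$. We may take $\Lambda(\om'',I_t,j)$ to be the first renewal time of $\om''$ within
distance $2M$ of $I_t$. The rule is traceable, in contradiction of Proposition \ref{prop:surgery}.

It follows that the event $Y$ that $0$ is a renewal time has $\nu(Y)>0$. Under
$\nu(\cdot\mid Y)$, the word $x$ is a stationary, doubly infinite sequence of irreducible bridges.
Let $Q$ be the law of one of them. By Kac's lemma, its mean length is $\lambda'=1/\nu(Y)<\oo$.
By Abramov's formula, the sequence has entropy $\lambda'\log\mu$, whence $H(Q)\ge\lambda'\log\mu$.
By Jensen's inequality and \eqref{eq:kraft},
$$
0\le H(Q)-\lambda'\log\mu=\sum_{\beta:\,Q(\beta)>0}Q(\beta)\log\frac{\mu^{-|\beta|}}{Q(\beta)}
\le\log\sum_{\beta:\,Q(\beta)>0}\mu^{-|\beta|}\le0.
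$$
Equality holds throughout, so that $Q(\beta)=\mu^{-|\beta|}$ for all $\beta\in\sI$.
This proves \eqref{eq:finite}.
\end{proof}

\section{Folding a bridge}\label{sec:fold}

\begin{proposition}\label{prop:fold}
Assume \eqref{eq:climb}. If $\sH$ is unimodular and $G$ has at least quintic growth,
then \eqref{eq:finite} is false.
\end{proposition}

We assume \eqref{eq:finite} throughout this section, and seek a contradiction.
The \emph{ascending walk} from $y\in O$ is the infinite SAW obtained by repeatedly appending an
irreducible bridge $\beta$, chosen with probability $\mu^{-|\beta|}$. By \eqref{eq:mtp}, the
irreducible bridges that \emph{end} at a given vertex of $O$ also have total weight $1$, and they
have the same mean length and mean height. On traversing them backwards, we obtain the
\emph{descending walk}. (Unimodularity is used similarly in \cite{GL}, as a substitute for reflection.)
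Let $p^+(y,v)$ and $p^-(y,v)$ be the probabilities that the ascending and descending walks from $y$ visit $v$.

\begin{lemma}\label{lem:square}
We have that $\sum_{v\in V}p^\pm(y,v)^2<\oo$.
\end{lemma}

\begin{proof}
For $y,z\in O$, let $P(y,z)$ be the total weight of the irreducible bridges from $y$ to $z$.
The matrix $P$ is $\sH$-invariant and doubly stochastic.

Any $y,z\in O$ are joined by a chain of bridges, if these may be traversed in either direction.
To see this, take a walk from $y$ to $z$. Precede it by an $\sH$-image of the walk of $\zeta^r$, from
some $y'$ to $y$, and follow it by another, from $z$ to some $z'$. For large $r$, the loop-erasure of the
whole is a bridge from $y'$ to $z'$, and $y,y',z',z$ is the required chain.

There exists $r_0$ such that $O$ is connected by steps of $G$-distance at most $r_0$, and these steps
fall into finitely many $\sH$-orbits. Choose a chain of irreducible bridges for one step in each orbit.
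Let $G'$ be the graph on $O$ whose edges are the $\sH$-images of the pairs of endpoints of the chosen bridges.
It is connected, locally finite, transitive, and quasi-isometric to $G$, and $P(y,z)+P(z,y)$ is bounded
away from $0$ on its edges. A transitive graph of at least quintic growth satisfies the
$5$-dimensional isoperimetric inequality, and hence the corresponding Nash inequality
(see \cite{CSC} and \cite[Sects 4, 14]{Wo}). On applying this to $G'$, we find that
\begin{equation}\label{eq:nash}
\|f\|_2^{2+4/5}\le C\|f\|_1^{4/5}\sum_{y,z}P(y,z)\bigl(f(y)-f(z)\bigr)^2,\qquad f\in\ell^1(O).
\end{equation}

We now use Nash's argument \cite{Nash}. Let $f_t=e^{t(P-I)}(w_0,\cdot)$, which is a probability vector.
Since $P$ is doubly stochastic,
$$
\frac{d}{dt}\|f_t\|_2^2=-\sum_{y,z}P(y,z)\bigl(f_t(y)-f_t(z)\bigr)^2\le-C^{-1}\|f_t\|_2^{2+4/5}.
$$
Therefore $\|f_t\|_2=O((1+t)^{-5/4})$, and
$$
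B:=\sum_{k\ge0}P^k(w_0,\cdot)=\int_0^\oo f_t\,dt\in\ell^2(O).
$$

Let $A(z,v)$ be the total weight of the irreducible bridges from $z$ that visit $v$. The row sums of $A$
equal $\lambda+1$, and its column sums are bounded by \eqref{eq:mtp2}. By the Schur test, $A$ is
bounded on $\ell^2$. Since $p^+(w_0,v)\le\sum_zB(z)A(z,v)$, the claim holds for $p^+$.
The proof for $p^-$ is the same, with bridges reversed and $P$ transposed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fold}]
Lemma \ref{lem:square} has two consequences. First, two independent ascending walks from the same vertex
have almost surely only finitely many common vertices, and likewise for two descending walks. Fix $M$ such
that, in either case, with probability at least $\frac78$ all common vertices lie within the first $M$ steps of
both walks. Secondly, by $\sH$-invariance and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:far}
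\sum_vp^-(y,v)\,p^+(z,v)\to0\qquad\text{as the distance between $y,z\in O$ tends to }\oo.
\end{equation}

Let $s\lambda$ be the mean height of an irreducible bridge, so that $s>0$. Let $\eps>0$ be small, and let $K$ be a large
integer. Choose integers
\begin{equation}\label{eq:range}
k_1,k_3\in[3K,4K],\qquad k_2\in[K,2K].
\end{equation}
Starting from $w_0$, run the ascending walk for $k_1$ bridges, then the descending walk for $k_2$ bridges,
and then the ascending walk for $k_3$ bridges. The result is a walk $\om$ with three \emph{strands}
and two marked \emph{corners}. Each possible marked walk has probability $\mu^{-|\om|}$, and it determines
$(k_1,k_2,k_3)$. Consider the following events.
\begin{enumerate}[\rm(i)]
\item The length of strand $j$ is within $\eps K$ of $\lambda k_j$. For each $i$, the height gained in its
first $i$ steps is within $\eps K$ of $(-1)^{j-1}si$.
\item Consecutive strands meet only within $M$ steps, along each, of their common corner.
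\item The first and third strands are disjoint.
\end{enumerate}
By \eqref{eq:finite} and the strong law of large numbers, the probability of (i) tends to $1$ as
$K\to\oo$, uniformly in \eqref{eq:range}. By \eqref{eq:mtp}, the probability of an $\sH$-invariant event
may be computed with either corner placed at $w_0$. Seen from the first corner, the first two strands
are initial parts of independent descending walks. Seen from the second corner, the last two strands
are initial parts of independent ascending walks. Thus (ii) has probability at least $\frac34$.
With the first corner at $w_0$, and given the middle strand, the outer strands are initial parts of
independent descending and ascending walks from the two corners. The distance between the corners tends to
infinity in probability, and so the probability of (iii) tends to $1$ by \eqref{eq:far}.

Let $\Omega$ be the set of marked walks satisfying (i)--(iii), for all choices in \eqref{eq:range}.
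For $K\ge K_0(\eps)$, we have shown that
\begin{equation}\label{eq:lower}
\sum_{\om\in\Omega}\mu^{-|\om|}\ge\tfrac12K^3.
\end{equation}

For $\om\in\Omega$, replace the $2M$-step subwalk centred at each corner by its loop-erasure. By (ii) and (iii),
the result $\om^*$ is a SAW. By (i) and \eqref{eq:range}, each outer strand has greater height than
the middle strand, provided $\eps$ is small. Therefore $\om^*$ is a bridge from $w_0$, and
$|\om^*|\le|\om|\le11\lambda K$.

By (i), the height profile of $\om^*$ is uniformly within $O(\eps K)$ of a continuous, piecewise linear
function with slopes $s,-s,s$. Its breakpoints are the times of the corners, and its three pieces
have lengths at least $\lambda K/2$. If two such functions differ uniformly by $O(\eps K)$, then their
breakpoints differ by $O(\eps K)$. Thus $\om^*$ determines the time of each corner to within $O(\eps K)$.
Given these times, there are boundedly many ways to restore the erased loops. Hence the map
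$\om\mapsto\om^*$ is at most $C(\eps K)^2$-to-one for large $K$, where $C$ is independent of $\eps$ and $K$.

The total weight of the $n$-step bridges from $w_0$ is the probability that the ascending walk has a
renewal at time $n$, and is therefore at most $1$. It follows that
$$
\sum_{\om\in\Omega}\mu^{-|\om|}\le\sum_{\om\in\Omega}\mu^{-|\om^*|}\le C(\eps K)^2\cdot11\lambda K.
$$
This contradicts \eqref{eq:lower} when $\eps$ is small.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The compact Lie group $\sK$ has finitely many components. On passing to a finite-index subgroup of $\sH$,
we may assume that $\sK$ is connected. Split $\RR^d$ into the space of $\sK$-fixed vectors and its
orthogonal complement. Each coordinate of $F$ in the first space is a real height function.
By a union bound, it suffices to treat the following two cases.

\medskip\noindent
{\bf Assume $F=h$ is a real height function.}
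If \eqref{eq:main} fails, then Lemma \ref{lem:maximal} and \eqref{eq:covariant} provide a maximal
measure under which $U$ is a non-zero constant. In particular, $h$ is unbounded. After changing its
sign if necessary, we have $U>0$, and we may assume \eqref{eq:climb}. Propositions \ref{prop:renewal} and
\ref{prop:fold} now contradict one another.

\medskip\noindent
{\bf Assume $\sK$ is connected and fixes no non-zero vector.}
The increments of $F$ span a $\sK$-invariant subspace, which we may take to be the whole of $\RR^d$.
We shall bend a drifting walk back and forth. This resembles the stickbreaking of \cite{DH}, but the
rotations will be supplied by inserted words.

Let $w\in W$, and let $\sK_w$ be the closure of the set of $\pi(g)$ as $g$ ranges over the final frames of
$w$-words. It is a closed subsemigroup of a compact group, and hence a subgroup. For $\g\in\sH$, the word of a
walk from $w$ to $\g w$ has a final frame $g$ with $\g\in g\,\Stab_w$. The group $\pi(\Stab_w)$ is finite,
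since it permutes the vectors $F(v)-F(w)$ with $v$ in any ball about $w$, and these vectors span $\RR^d$ when the ball is large.
Thus $\sK_w$ has finite index in the connected group $\sK$, and $\sK_w=\sK$. By compactness, for any $\delta>0$,
\begin{equation}\label{eq:steer}
\text{the rotations $\pi(g)$ of $w$-words of some bounded length are $\delta$-dense in $\sK$.}
\end{equation}

Suppose that \eqref{eq:main} fails. Let $\nu$ be given by Lemma \ref{lem:maximal}, with $|U|=s>0$, and
let $U_0$ lie in the support of the law of $U$. The orbit $\sK U_0$ is connected and is not a single point, so
there exists $\kappa\in\sK$ with $U_1:=\kappa U_0\ne\pm U_0$. Let $u_+$ and $u_-$ be the unit vectors
in the directions of $U_0+U_1$ and $U_0-U_1$. Since $|U_0|=|U_1|$, there exists $\eta>0$ with
\begin{equation}\label{eq:angles}
\langle u_+,U_j\rangle\ge4\eta,\qquad(-1)^j\langle u_-,U_j\rangle\ge4\eta,\qquad j=0,1.
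\end{equation}
Let $\sR$ be the set of $x$ for which $U(x)$ exists, $|U(x)-U_0|<\eta$, and
$$
|F(x_m)-F(x_0)-mU(x)|\le\eta|m|+\ell_0,\qquad m\in\ZZ.
$$
By Lemma \ref{lem:velocity}, we may choose $\ell_0$ such that $\nu(\sR)>0$.

Let $\kappa_j$ be the identity for even $j$, and $\kappa$ for odd $j$. Given $x\in\sR$ and a selection $J$,
choose the insertions in order. If $t$ is the $j$th element of $J$, use \eqref{eq:steer} to choose
$\xi_t$, of bounded length, such that the frame $g$ of $\om'$ at the end of $\xi_t$ satisfies
$\|\pi(g)-\kappa_j\|\le\eta/s$. Set $D_j=\pi(g)U(\theta^tx)$, and $D_0=U(x)$. Then
$|D_j-\kappa_jU_0|\le2\eta$. By \eqref{eq:covariant}, the same vector $D_j$ is obtained from the frame
and the time at the other end of leg $j$.

The selected times are regular. Hence the increment of $F$ over any $m$ steps of leg $j$ that adjoin an
insertion is within $\eta m+\ell_0$ of $mD_j$, and so within $3\eta m+\ell_0$ of $m\kappa_jU_0$.
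By \eqref{eq:angles}, both $\langle u_+,F\rangle$ and $(-1)^j\langle u_-,F\rangle$ increase by
at least $\eta m-\ell_0$ over these steps.

The first of these facts shows that we have a surgery rule with $\psi=\langle u_+,F\rangle$.
Let $t$ be the $j$th element of $J$, and write $\phi(i)=(-1)^{j-1}\langle u_-,F(\om''_i)\rangle$.
The second fact, applied to legs $j-1$ and $j$, shows that
$$
\phi(i)\le\phi(s_t)-\eta|i-s_t|+C,\qquad i\in I_t,
$$
where $C$ is independent of $N$. Let $\Lambda(\om'',I_t,j)$ be the first point of $I_t$ at which $\phi$
attains its maximum over $I_t$. This point lies within $C/\eta$ of $s_t$, and so the rule is traceable.
This contradicts Proposition \ref{prop:surgery}, and the theorem is proved. \qed

\end{document}
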